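\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\normal}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}

\title[Realizing extendable mapping class groups]{Realizing extendable mapping class groups of surfaces in simply connected $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
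For every $g\geq2$, we determine the subgroups of $\Mod(\Sigma_g)$ that occur as extendable subgroups of smoothly embedded surfaces in $S^4$. They are the recursively enumerable subgroups that preserve an even spin structure. The answer is the same for diffeomorphisms and for homeomorphisms, and each such subgroup is realized in both senses at once by infinitely many surfaces. We also solve the problem for null-homologous surfaces in any closed simply connected smooth $4$-manifold. The construction uses a single relation in a surface exterior to retain a prescribed quotient of a $3$-manifold group, which leaves a second relation available for Dehn surgery.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

An embedding of a surface in a $4$-manifold singles out the mapping classes that the ambient manifold can realize. Let $X$ be a closed, connected, oriented smooth $4$-manifold. By a \emph{surface} $F\subset X$ we mean a smoothly embedded copy of the closed oriented surface $\Sigma_g$. We write
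\[
E_X^+(F)\leq E^+_{X,\TOP}(F)\leq\Mod(\Sigma_g)
\]
for the groups of classes induced by diffeomorphisms and by homeomorphisms of $(X,F)$ that preserve both orientations. These are the \emph{extendable subgroups}. We omit $X$ when it is $S^4$. The realization problem is to decide which subgroups arise in this way; see \cite[Problem~4.39]{K3} and \cite{Niu}.

A subgroup $H\leq\Mod(\Sigma_g)$ is \emph{recursively enumerable} if an algorithm lists the words, in a finite generating set of $\Mod(\Sigma_g)$, that represent elements of $H$. Every finitely generated subgroup has this property. A spin structure on $\Sigma_g$ is \emph{even} if its Arf invariant is zero.

\begin{theorem}\label{thm:main}
Let $g\geq2$ and $H\leq\Mod(\Sigma_g)$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H=E^+(F)$ for some surface $F\subset S^4$.
\item $H=E^+_{\TOP}(F)$ for some surface $F\subset S^4$.
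\item There are infinitely many pairwise topologically inequivalent surfaces $F\subset S^4$ with
\[
E^+(F)=E^+_{\TOP}(F)=H.
\]
\item $H$ is recursively enumerable and preserves an even spin structure.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:ambient}
Let $X$ be a closed, oriented, simply connected smooth $4$-manifold. If $X$ is spin, Theorem~\ref{thm:main} holds for null-homologous surfaces in $X$. If $X$ is not spin, it holds for these surfaces with the spin condition deleted from \textup{(iv)}.
\end{theorem}

Thus every finitely generated subgroup of an even spin mapping class group is the exact extendable subgroup of a surface in $S^4$, with no increase in genus. This applies to its finite subgroups, its pseudo-Anosov cyclic subgroups, and its subgroups of finite index. The Torelli group occurs as well. There are also surfaces of genus two for which no algorithm decides whether a given mapping class extends. Our construction does not apply to tori, and we leave the case $g=1$ open.

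Montesinos \cite{Montesinos} in genus one, and Hirose \cite{Hirose} in general, showed that the extendable subgroup of the unknotted surface is the full stabilizer of its even spin structure. The spin obstruction is developed in \cite{DLWY}. Wang and Wang \cite{WW} showed that it is the only obstruction to extending one given mapping class over some embedding. Surfaces in other $4$-manifolds over which every class extends appear in \cite{HY}. In the opposite direction, Liu, Ni, Sun and Wang \cite{LNSW} found tori with finite extendable subgroup, and Baykur and Sunukjian \cite{BS} found a surface with trivial extendable subgroups in a hyperbolic $4$-manifold.

The closest earlier work is that of Niu. After studying a single rim surgery \cite{NiuSingle}, Niu realized the trivial subgroup in both categories, for every $g\geq3$ and every simply connected $X$ \cite{Niu}. That proof bounds the extendable subgroup from above using the exterior group, its meridian $\mu$, and the \emph{push-off homomorphism} from $\pi=\pi_1(\Sigma_g)$ to the exterior group. We take from it the use of centralizers in an amalgam to recognize a curve. For a general subgroup, the main difficulty is the lower bound. One has to produce diffeomorphisms of a surface exterior whose push-off is injective. The next theorem supplies them.

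\begin{theorem}\label{thm:family}
Let $g\geq2$, let $q$ be an even spin structure on $\Sigma_g$, and let $G_0$ be a finitely presented group. There are a group $G\geq G_0$ and surfaces
\[
F_\rho\subset S^4,\qquad \rho\in\Hom(\pi,G_0),
\]
with exterior group $G$ and push-off $\rho$, that have the following property. If $f\in\Mod(\Sigma_g)$ preserves $q$ and $\rho'$ is conjugate in $G_0$ to $\rho\circ f_*$, then an orientation-preserving diffeomorphism $(S^4,F_{\rho'})\to(S^4,F_\rho)$ induces $f$.
\end{theorem}

We now outline the proof. If a $3$-manifold $M$ has boundary $\Sigma_g$, then the surface $\Sigma_g\times0\subset\partial(M\times D^2)$ has exterior $M\times S^1$. For suitable $M$, surgery on $g$ loops in $M$ turns the ambient manifold into $S^4$. The resulting pair is unchanged if we alter one loop modulo the others, or if we change $M$ by a suitable Dehn surgery along one of the loops. However, the surgeries kill $\pi_1(M)$, and the push-off dies with it.

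We show that a prescribed acyclic quotient $C$ of $\pi_1(M)$ can be retained. We take the connected sum with a $2$-knot and insert a long word into \emph{one} of the loops. This one relation implies all the relations needed for $C$. Since $g\geq2$, the word can be passed from one loop to another, and both operations remain available. We then show that these operations realize cobordisms of links colored by $C$. Acyclicity of $C$ provides the cobordisms needed for Theorem~\ref{thm:family}.

Two earlier ideas enter the long word. Miyazaki \cite{Miyazaki} and Kanenobu \cite{Kanenobu} used coprimality to make one relation act separately on several twist-spun summands. MacManus and Vankov \cite{MV}, building on work of Ren, embedded every finitely presented group in a Baumslag--Solitar group modulo one relation, which makes a word commute with the stable letter. Lemma~\ref{lem:BS} uses their form of presentation. We prove it directly because we must also prescribe how the stable letter acts.

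\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:necessary} proves the necessary conditions. Section~\ref{sec:word} constructs the $2$-knots and the long word. Section~\ref{sec:triples} converts $3$-dimensional moves into diffeomorphisms of surface exteriors. Sections~\ref{sec:links} and~\ref{sec:action} study those moves and prove Theorem~\ref{thm:family}. Section~\ref{sec:proofs} chooses the push-off and proves the main results.

\section{Necessary conditions for extendability}\label{sec:necessary}

Fix $g\geq2$ and write $\Sigma=\Sigma_g$. We identify a spin structure with its quadratic form $q$ on $H_1(\Sigma;\Z/2)$, so that $q(d)=0$ when the induced structure on a simple closed curve $d$ bounds. We use the convention $[u,v]=uvu^{-1}v^{-1}$.

Let $X$ be simply connected and let $F\subset X$ be null-homologous, with exterior $E_F$. Then $H_1(E_F)\cong\Z$ is generated by $\mu$. We identify $\partial E_F$ with $\Sigma\times S^1$ using the Seifert framing, for which all push-offs are null-homologous.

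\begin{lemma}[Passing to the exterior]\label{lem:exterior}
A class $f$ lies in $E_X^+(F)$ if and only if $f\times\id$ extends to a diffeomorphism of $E_F$. The same holds for $E^+_{X,\TOP}(F)$ and homeomorphisms.
\end{lemma}

\begin{proof}
This is the normalization used in \cite[\S2]{Niu}. By uniqueness of normal bundles, which in the topological case is \cite[\S9.3]{FQ}, an extension of $f$ can be made a bundle map near $F$. It then differs from $f\times\id$ by a map $\Sigma\to SO(2)$. This map is null-homotopic because the Seifert framing is preserved. For the converse, extend by $f\times\id$ over $\Sigma\times D^2$.
\end{proof}

\begin{proposition}[The two restrictions]\label{prop:necessary}
Both $E^+_X(F)$ and $E^+_{X,\TOP}(F)$ are recursively enumerable. If $X$ is spin, both preserve an even spin structure.
\end{proposition}

\begin{proof}
If $X$ is spin, its spin structure is unique, so homeomorphisms preserve it. Together with the Seifert framing it induces a spin structure on $F$, which is invariant by Lemma~\ref{lem:exterior}. This structure extends over a Seifert hypersurface and is therefore even.

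Triangulate $E=E_F$ as a polyhedron with rational vertices, and represent generators of $\Mod(\Sigma)$ by rational PL maps. In dimension four, $f\times\id$ extends smoothly exactly when it extends to a PL homeomorphism. That homeomorphism can be taken rational. Listing rational PL homeomorphisms enumerates $E_X^+(F)$.

For homeomorphisms we use the $\alpha$-approximation theorem of Chapman and Ferry \cite{CF}, extended to dimension four in \cite{FW}. It gives $\varepsilon>0$, depending only on $E$, with the following property. Suppose $h,h':E\to E$ restrict to inverse homeomorphisms of $\partial E$. Suppose also that there are homotopies $hh'\simeq\id$ and $h'h\simeq\id$ relative to $\partial E$, such that the tracks of the first and the $h$-images of the tracks of the second have diameter less than $\varepsilon$. Then $h$ is homotopic, as a map of pairs, to a homeomorphism.

Fix a rational such $\varepsilon$. We can list all rational PL data of this kind with $h|_{\partial E}=f\times\id$. Each resulting $f$ is topologically extendable, since homotopic homeomorphisms of $\Sigma\times S^1$ are isotopic. Conversely, if a homeomorphism extends $f\times\id$, then sufficiently close PL approximations to it and to its inverse provide such data.
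\end{proof}

\section{One relation that implies many commutation relations}\label{sec:word}

In this section we construct the long word. Let $\Omega$ and $\Phi$ be disjoint sets of five points each, and put
\[
P=\Alt(\Omega\sqcup\Phi),\qquad B=\Alt(\Phi).
\]

\begin{proposition}[The long word]\label{prop:word}
For every $n\geq1$ there are a smooth $2$-knot in $S^4$ with group $\Lambda_n$ and meridian $\mu$, elements $\widetilde b\in\Lambda_n$ for $b\in B$ that commute with $\mu$, and a word $R(\eta_1,\ldots,\eta_n)$ with coefficients in $\Lambda_n$, such that the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The group $Q_n=\Lambda_n/\normal{R(1,\ldots,1)}$ contains $P$. In it, $\widetilde b=b$ and $\langle B,\mu\rangle\cong B\times\Z$.
\item Let $\Lambda_n\to G$ be a homomorphism, and let $\eta_1,\ldots,\eta_n\in G$ commute with $\mu$. Then the following are equivalent:
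\begin{itemize}
\item $R(\eta)$ commutes with $\mu$;
\item $R(\eta)=1$;
\item the homomorphism factors through $Q_n$, and every $\eta_j$ centralizes the image of $P$.
\end{itemize}
\end{enumerate}
\end{proposition}

We use two standard constructions. First, let $\omega$ be a loop in the exterior of a surface in a simply connected $X$. In $X$ it is isotopic to a small round circle. Replacing its neighborhood by a $2$-knot exterior, with the appropriate gluing, therefore gives $X$ again. We call this a \emph{satellite operation along $\omega$}. If $\omega$ has infinite order, the new exterior group is the amalgam of the old one with the $2$-knot group, whose meridian is identified with $\omega$. Connected sum is the case $\omega=\mu$.

Second, for a group $G$ let $V(G)$ be the labelled Thompson group. It is the semidirect product of the group of locally constant $G$-valued functions on the Cantor set with Thompson's group $V$. Placing a label on one half of the Cantor set gives a natural embedding $\iota:G\to V(G)$. We need three facts:
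\begin{itemize}
\item $V(G)$ is integrally acyclic \cite[Theorem~A]{PW};
\item $V(G)$ is finitely presented if $G$ is;
\item elements of $G$ whose images under $\iota$ are conjugate are already conjugate in $G$.
\end{itemize}
For the last two, see \cite{WWZZ} and the introduction of \cite{PW}.

Fix an embedding $B\leq V$. Every nontrivial element of $B$ normally generates $V(G)$. Indeed, $V$ is simple. Modulo $V$, a label on a proper cylinder equals the same label on either half of that cylinder, so it equals its own square.

\subsection{Twist-spun trefoils}

Let $J=\langle x,x'\mid xx'x=x'xx'\rangle$ be the trefoil group. Its commutator subgroup contains
\[
z=x^2(xx')^{-1},\qquad \lambda=(xx')^3x^{-6}.
\]
Here $z^{-1}xz=x'$, and the longitude $\lambda$ commutes with $x$. Let $J_p$ be the quotient in which $x^p$ is central. It is the group of the $p$-twist-spun trefoil \cite{Zeeman}.

\begin{lemma}[Comparison of homomorphisms]\label{lem:trefoil}
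\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $\beta,\beta':J_p\to G$ be homomorphisms. Suppose that conjugation by $b\in G$ acts on both images as conjugation by $x^e$, where $\gcd(e,p)=1$. If $\beta(z)\beta'(z)^{-1}$ commutes with $b$, then $\beta=\beta'$ on $[J_p,J_p]$.
\item For $\beta$ and $b$ as in \textup{(i)}, if $y$ and $[\beta(z),y]$ commute with $b$, then $y$ centralizes $\beta([J_p,J_p])$.
\item If $p\geq7$, then $\langle x,\lambda\rangle\cong\Z^2$ in $J_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements $x^e$, $(x')^e$ and the central element $x^p$ generate $J_p$. Thus each $t\in[J_p,J_p]$ equals $\omega(x^e,(x')^e)$ for a word $\omega$ with zero exponent sums. Since $\beta(x)^{-e}b$ centralizes the image of $\beta$,
\[
\beta(t)=\omega\bigl(b,\beta(z)^{-1}b\beta(z)\bigr).
\]
The same formula holds for $\beta'$, and the hypothesis makes the right sides equal. This proves (i). For (ii), take $\beta'=y\beta y^{-1}$.

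For (iii), map $J$ onto the $(2,3,p)$ triangle group in $\mathrm{PSL}_2(\R)$, with $x$ a rotation through $2\pi/p$. Since $H^2(J;\Z)=0$, this lifts to the universal cover. After multiplying by a homomorphism to the center, we may assume that $x^p$ maps to a generator $\delta$ of the center. The lift then factors through $J_p$. If $(xx')^3$ maps to $\delta^k$, then $\lambda^p$ maps to $\delta^{kp-6}\neq1$. So $\lambda$ has infinite order, and abelianization separates it from $x$.
\end{proof}

\subsection{Encoding a finitely presented group}

\begin{lemma}[The Baumslag--Solitar step]\label{lem:BS}
Let $U$ be finitely presented and let $u_0\in U$. There are a $2$-knot group $\Lambda$ with meridian $\mu$, an element $W\in\Lambda$, and elements $\widehat u\in\Lambda$ for $u\in U$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Some homomorphism from $\Lambda$ to a group containing $U\times\langle\zeta\rangle\cong U\times\Z$ sends $W\mapsto1$, $\widehat u\mapsto u$ and $\mu\mapsto u_0\zeta$.
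\item Suppose that, in a quotient of $\Lambda$, one of the elements $\widehat uW$ commutes with a positive power of $\mu$. Then $W=1$ there, the map $\theta:u\mapsto\widehat u$ is a homomorphism, and $\mu$ acts on $\theta(U)$ as conjugation by $\theta(u_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may enlarge $U$ to $V(U)\times V(U)$. Thus we assume that $U$ is acyclic and has a presentation $\langle u_1,\ldots,u_s\mid r_1,\ldots,r_m\rangle$ whose generators have infinite order.

The group $\langle\mu,a\mid\mu a^7\mu^{-1}=a^8\rangle$ is a $2$-knot group. To see this, take an unknotted sphere in $S^1\times S^3$, let $a$ be the circle factor, and perform surgery on the relator. In the ambient manifold this loop is homotopic to $a^{-1}$, so the result is $S^4$. By satellite operations, attach copies $J_{7,i}$ of $J_7$ and $J_{8,i}$ of $J_8$ along $x=a$, for $1\leq i\leq s$. This defines $\Lambda$. Let $v_i\in J_{7,i}$ and $v_i'\in J_{8,i}$ be the longitudes.

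For $u\in U$, choose a word $\omega_u$ with zero exponent sums representing $u$, and put $\widehat u=\omega_u(v)$. Choose words $\varphi_j$ representing $u_0u_ju_0^{-1}$, and set $e_j=\varphi_j(v)^{-1}\mu v_j'\mu^{-1}$. Consider the finite sets
\[
S_7=\{r_k(v),\ v_j^{-1}v_j',\ e_j\},\qquad
S_8=\{v_j^{-1}v_j',\ \mu^{-1}e_j\mu\}.
\]
The elements of $S_7$ commute with $a^8$, and those of $S_8$ commute with $a^7$.

List the commutators $[z_{7,i},y]$, for all $i$ and all $y\in S_7$, as $k_1,\ldots,k_N$. List the commutators $[z_{8,i},y]$, $y\in S_8$, as $k_1',\ldots,k_N'$. We pad the shorter list with identities. All these elements commute with $a^{56}$. Define
\[
W=\prod_{j=1}^N\mu^jk_j'\mu^{-j}\cdot\prod_{j=1}^N\mu^{-j}k_j\mu^j .
\]
Since $\mu^ja^{7^j}\mu^{-j}=a^{8^j}$, the $j$-th factor of the first product commutes with $a^{8^{j+1}}$. The $j$-th factor of the second commutes with $a^{7^{j+1}}$.

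For (i), start with $U\times\langle\zeta,a\mid\zeta a^7\zeta^{-1}=a^8\rangle$. Amalgamate each $J_{p,i}$ along $x=a$ and $\lambda=u_i$, as allowed by Lemma~\ref{lem:trefoil}(iii). Sending $\mu$ to $u_0\zeta$ defines a homomorphism on $\Lambda$. It kills $S_7$ and $S_8$, and hence $W$.

For (ii), note that $\widehat uW$ commutes with $a^{56^l}$ for every $l>N$. Choose $l$ so that it also commutes with $\mu^l$. Conjugating by $\mu^{\pm l}$ shows that it commutes with $a^{64^l}$ and $a^{49^l}$, and therefore with $a$. Since $\widehat u$ commutes with $a$, so does $W$.

We now remove the factors of $W$. Suppose that $k_i=1$ for $i>j$. All remaining factors other than $\mu^{-j}k_j\mu^j$ commute with $a^{7^j8^{N+1}}$, so this factor does too. Hence $k_j=[z_{7,i},y]$ commutes with $a^{8^{N+1+j}}$. By Lemma~\ref{lem:trefoil}(ii), $k_j=1$ and $y$ commutes with $v_i$. Descending induction removes the second product. The same argument with $a^{8^j}$ then shows that $k_j'$ commutes with $a^{7^j}$, and removes the first product. Thus $W=1$, the set $S_7$ centralizes all $v_i$, and $S_8$ centralizes all $v_i'$.

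In particular, the $r_k(v)$ are central in $\langle v_1,\ldots,v_s\rangle$. Write $U=\mathsf F/\mathsf R$ for the chosen presentation. Since $H_1(U)=H_2(U)=0$, Hopf's formula gives $[\mathsf F,\mathsf F]/[\mathsf F,\mathsf R]\cong U$. Hence $\theta$ is a homomorphism and does not depend on the words $\omega_u$.

The elements $v_j^{-1}v_j'$ are central in $\langle v,v'\rangle$, so $\omega_u(v')=\omega_u(v)$. The $e_j$ are central in $\langle v,\mu v'\mu^{-1}\rangle$. Therefore
\[
\mu\theta(u)\mu^{-1}=\omega_u(\mu v'\mu^{-1})=\omega_u(\varphi(v))=\theta(u_0uu_0^{-1}).\qedhere
\]
\end{proof}

\subsection{A commutation criterion}

Write $\Omega=\{1,\ldots,5\}$ and $s_0=(1\,2\,3\,4\,5)\in P$.

\begin{lemma}[Centralizing the alternating group]\label{lem:alternating}
Let $P\to G$ be a homomorphism, suppressed from the notation. Let $\mu\in G$ act on $P$ as conjugation by $s_0$, and let $\eta$ commute with $\mu$. Suppose that
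\[
[h,\eta^{\pm1}]^{-1}\,e\,[h,\eta^{\pm1}]
\]
commutes with $\mu$ for both signs, all $h\in P$, and all $e\in C_P(s_0)$. Then $\eta$ centralizes $P$.
\end{lemma}

\begin{proof}
The element $\zeta=s_0^{-1}\mu$ centralizes $P$. Put $\alpha(e)=\eta^{-1}e\eta$. The hypothesis for the positive sign says that $\alpha(h^{-1}eh)$ commutes with $h^{-1}\mu h$. All $5$-cycles are conjugate in $P$, so
\begin{equation}\label{eq:test}
[\alpha(e),s\zeta]=1\quad\text{whenever $s$ is a $5$-cycle and $e\in C_P(s)$.}
\end{equation}

Let $e$ be a $3$-cycle, and let $s$ range over the $5$-cycles on the other seven points. The elements $s\zeta$ generate a group whose commutator subgroup is the image of the alternating group on those points. This group therefore also contains $\zeta$. So $\alpha(e)$ commutes with $\zeta$ and with every element of $P$ supported away from $e$. In particular, $\zeta$ centralizes $\alpha(P)$. Since $\eta$ commutes with $\mu$, it follows that
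\[
s_0\alpha(e)s_0^{-1}=\alpha(s_0es_0^{-1})\qquad(e\in P).
\]

Let $h\in\Alt(\Omega)$, and fix distinct $\phi,\phi'\in\Phi$. The $3$-cycles $e=(i\,\phi\,\phi')$ generate $P$. On the support of each of them, $h$ agrees with a power of $s_0$. The preceding paragraph gives $h\alpha(e)h^{-1}=\alpha(heh^{-1})$. Thus $\alpha(h)^{-1}h$ centralizes $\alpha(P)$. Applying this to $\eta^{-1}$ and conjugating by $\eta^{-1}$ shows that it also centralizes $P$. Hence $h\mapsto\alpha(h)^{-1}h$ is a homomorphism with abelian image. As $\Alt(\Omega)$ is perfect, $\alpha$ fixes it pointwise.

Finally, take $s=(1\,2\,3\,4\,\phi)$ with $\phi\in\Phi$, and $e=(1\,2\,3)$. Both $e$ and $ses^{-1}$ are fixed by $\alpha$, so $s^{-1}\alpha(s)$ commutes with $e$. It also commutes with $s$, by \eqref{eq:test}. Since $\langle s,e\rangle$ is perfect, $s$ is a word in $s,e$ with zero exponent sums. Hence $\alpha(s)=s$. These $5$-cycles and $\Alt(\Omega)$ generate $P$.
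\end{proof}

\subsection{The $2$-knots}

\begin{proof}[Proof of Proposition~\ref{prop:word}]
Choose distinct primes $p_1=5,p_2,\ldots,p_r$, with $p_i\geq7$ for $i\geq2$. Among the indices $i\geq2$ there is one \emph{naming index} for each $e\in C_P(s_0)$, and one \emph{testing index} for each tuple
\[
(e,h,j,\epsilon)\in C_P(s_0)\times P\times\{1,\ldots,n\}\times\{\pm1\}.
\]
Write $e_i$ for the element $e$ belonging to the index $i$.

Start with $P\times\langle t\rangle\times\langle t'\rangle\cong P\times\Z^2$, and put $u_0=s_0t'$. For each $i\geq2$, amalgamate $J_{p_i}$ along $x=u_0$ and $\lambda=e_it$. Call the result $U$, and let $\beta_i:J_{p_i}\to U$ be the inclusions.

Identify $\Omega$ together with one point of $\Phi$ with the projective line over $\mathbb F_5$. The usual surjection $J\to\mathrm{PSL}_2(\mathbb F_5)\leq P$ then sends $x$ to $s_0$. Multiplying by the abelianization $J\to\langle t'\rangle$ gives $\beta_1:J_5\to U$ with $\beta_1(x)=u_0$.

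Apply Lemma~\ref{lem:BS} to $(U,u_0)$. Take the connected sum of the resulting knot with the $p_i$-twist-spun trefoils, for $1\leq i\leq r$. Let $\Lambda_n$ be its group, and write $z_i,\lambda_i$ for the elements $z,\lambda$ of these new summands.

For $b\in B$, put $\widetilde b=\lambda_i\lambda_{i'}^{-1}$, where $i$ and $i'$ are the naming indices of $b$ and $1$. The groups $B$ and $\beta_1([J_5,J_5])=\mathrm{PSL}_2(\mathbb F_5)$ generate $P$. For each $h\in P$, choose a corresponding word $\widetilde h\in\Lambda_n$ in the $\widetilde b$ and the commutator subgroup of the summand $J_5$. It commutes with $\mu^5$. Put $X_i=[\widetilde h,\eta_j^\epsilon]$ for a testing index, and $X_i=1$ otherwise. Define
\[
R(\eta)=\Bigl(\prod_{i=1}^rX_iz_iX_i^{-1}\Bigr)\,\widehat u\,W,
\qquad u=\beta_r(z)^{-1}\cdots\beta_1(z)^{-1}.
\]

Suppose that the $\eta_j$ and $R(\eta)$ commute with $\mu$ in $G$. The product in parentheses commutes with $\mu^{p_1\cdots p_r}$, so $\widehat uW$ does too. Lemma~\ref{lem:BS} gives
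\[
R(\eta)=(X_1z_1X_1^{-1})\cdots(X_rz_rX_r^{-1})\;\theta\beta_r(z)^{-1}\cdots\theta\beta_1(z)^{-1}.
\]
Every factor except the middle two commutes with $\mu^{p_1\cdots p_{r-1}}$. Hence the product of the middle two does, and Lemma~\ref{lem:trefoil}(i) shows that they cancel. Repeating this from the middle outward gives $R(\eta)=1$. It also shows that, for every $i$, conjugation by $X_i$ agrees with $\theta\beta_i$ on the commutator subgroup of the $i$-th summand.

The indices with $X_i=1$ now give $\widetilde h=\theta(h)$ for all $h\in P$. At a testing index,
\[
X_i^{-1}\theta(e_it)X_i=\lambda_i
\]
commutes with $\mu$. Comparing with the index that has the same $(h,j,\epsilon)$ and $e=1$ removes the factor $t$. By Lemma~\ref{lem:alternating}, every $\eta_j$ centralizes $\theta(P)$. Thus all $X_i=1$, and $R(1,\ldots,1)=R(\eta)=1$.

This argument applies in particular to $G=Q_n$ and $\eta_j=1$, and we take $\theta(P)$ as the copy of $P$ there. If the last condition of (b) holds, then all $X_i=1$ and $R(\eta)=1$. This proves (b).

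For (a), extend the homomorphism of Lemma~\ref{lem:BS}(i) over the $i$-th summand by the product of $\beta_i$ and the abelianization to $\langle\zeta\rangle$. The extension kills $R(1,\ldots,1)$, and it is injective on $P$ and on $B\times\langle\mu\rangle$.
\end{proof}

\section{Surfaces from colored $3$-manifolds}\label{sec:triples}

We now turn $3$-dimensional data into surfaces. A framing of a knot in a spin $3$-manifold is \emph{even} if the spin structure extends over the corresponding $2$-handle.

\begin{definition}[Triples and moves]
Let $C$ be a group. A \emph{$C$-triple} $\cT=(M,\psi,\xi)$ consists of a compact connected spin $3$-manifold $M$ with an identification $\Sigma\cong\partial M$, a surjection $\psi:\pi_1(M)\to C$ up to conjugacy, and conjugacy classes $\xi_1,\ldots,\xi_g$ that normally generate $\pi_1(M)$. Two triples are \emph{equivalent} if they are related by isomorphisms and the following moves.
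\begin{enumerate}[label=\textup{(M\arabic*)}]
\item Replace one $\xi_i$ by a class that agrees with $\xi_i^{\pm1}$ modulo the normal closure of the others.
\item Represent the classes by disjoint knots. If $\psi(\xi_i)=1$, perform Dehn surgery on the $i$-th knot with an even framing, and replace $\xi_i$ by the dual knot.
\end{enumerate}
The \emph{rank} of a sequence of moves is the largest rank of the fundamental groups of the manifolds, and of the exteriors of the surgery knots, that occur in it.
\end{definition}

In a spin $4$-manifold, we always perform surgery on a loop with the framing for which the spin structure extends over the trace. Homotopic loops in a $4$-manifold are isotopic, so the result depends only on the conjugacy class of the loop. Performing the other surgeries first shows that one loop of a collection may be changed modulo the others. Let $X(\cT)$ be obtained from $\partial(M\times D^2)$ by surgery on $\xi_1,\ldots,\xi_g$.

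The next lemma is a form of Montesinos's symmetry of the unknotted torus \cite{Montesinos}.

\begin{lemma}[Exchanging a knot and its dual]\label{lem:twin}
Let $M^*$ be obtained by even surgery on $\gamma\subset M$, with dual knot $\gamma^*$. Give $S^1$ the bounding spin structure. The results of surgery on $\gamma\subset M\times S^1$ and on $\gamma^*\subset M^*\times S^1$ are diffeomorphic by a map that is the identity on $(M\setminus\nu\gamma)\times S^1$.
\end{lemma}

\begin{proof}
Let $N=\nu\gamma$, let $N^*$ be the new solid torus, and let $D$ be the trace of the surgery from $N$ to $N^*$. The double of $D$ along $N\sqcup N^*$ is the result of surgery on the core in $N\times S^1$. Turning $D$ upside down describes the same double as surgery on the core in $N^*\times S^1$. The descriptions agree on the boundary $\partial N\times S^1$. Both framings are the prescribed ones, since the spin structure extends over $D\times I$.
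\end{proof}

Consequently, $X(\cT)$ is unchanged by (M1) and by even surgery on any $\xi_i$, whatever its value under $\psi$.

For the rest of this section, $C$ is finitely presented and acyclic, and contains $B$ as a normally generating subgroup. For a surjection $\psi:\Pi\to C$, define
\[
\Psi:\Pi*B\longrightarrow C\times\Pi,\qquad
\Psi(x)=(\psi(x),x),\quad\Psi(b)=(b,1).
\]
The normal closure $\mathcal A$ of $B$ maps onto $C\times1$, so $\Psi$ is surjective. Put $K=\Psi^{-1}(1\times\Pi)$. A list $\eta_1,\ldots,\eta_n\in K$ is \emph{complete} if its image generates $1\times\Pi$ and the commutators $[\eta_j,b]$, $b\in B$, normally generate $\ker\Psi$.

\begin{lemma}[Complete lists]\label{lem:complete}
A surjection $\Pi\to\Pi'$ over $C$ sends complete lists to complete lists. For every $d$ there is an $n$ such that every $(\Pi,\psi)$ with $\Pi$ of rank at most $d$ has a complete list of length $n$.
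\end{lemma}

\begin{proof}
We have $\ker\Psi=K\cap\mathcal A$, the kernel of $\mathcal A\to C$. A surjection over $C$ maps $\mathcal A$ onto the corresponding subgroup for $\Pi'$, and so maps one kernel onto the other. This proves the first assertion.

The group $\mathcal A/[K,\mathcal A]$ is a central extension of $C$. It is perfect, being generated by conjugates of $B$. Since $H_2(C)=0$, it equals $C$. Thus $\ker\Psi=[K,\mathcal A]$ is normally generated by the commutators of $K$ with $B$. If $\Pi$ is free of finite rank, then $C\times\Pi$ is finitely presented, so finitely many of these commutators suffice. Hence a complete list exists in that case.

Fix a surjection from a free group $\mathsf F_r$ onto $C$, and extend it trivially to $\mathsf F_r*\mathsf F_d$. Every $(\Pi,\psi)$ of rank at most $d$ is a quotient of this one pair. Indeed, lift $\mathsf F_r\to C$ to $\Pi$, and multiply each generator of $\Pi$ by an element of the image so that it lies in $\ker\psi$. This gives the uniform bound.
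\end{proof}

\begin{proposition}[Lifting the moves]\label{prop:lift}
Fix $C$ and $d$. There is an $n$ such that each $C$-triple of rank at most $d$ determines a surface $F(\cT)\subset X(\cT)$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Its exterior group is
\begin{equation}\label{eq:group}
G=(C\times\langle\mu\rangle)*_{B\times\langle\mu\rangle}Q_n ,
\end{equation}
and its push-off is the composite $\pi\to\pi_1(M)\to C$.
\item Triples related by a sequence of moves of rank at most $d$ give pairs related by an orientation-preserving diffeomorphism that respects the identifications with $\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $n$ from Lemma~\ref{lem:complete}. Form the connected sum of $\Sigma\times0\subset\partial(M\times D^2)$ with the $2$-knot of Proposition~\ref{prop:word}. Its exterior $Z$ is obtained from $M\times S^1$ by replacing $D^3\times S^1$ with the $2$-knot exterior, where $D^3$ is a ball around an interior basepoint. With $\Pi=\pi_1(M)$,
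\[
\pi_1(Z)=(\Pi\times\langle\mu\rangle)*_{\langle\mu\rangle}\Lambda_n .
\]
We lift elements of $\Pi*B$ to $\pi_1(Z)$ by writing them as words and replacing each $b$ with $\widetilde b$. All such lifts commute with $\mu$.

Choose a complete list $\eta$, elements $\widetilde\xi_i\in K$ with $\Psi(\widetilde\xi_i)=(1,\xi_i)$, and an index $j$. Perform surgery in $Z$ on the loops
\[
r_j=\widetilde\xi_j\,R(\eta),\qquad r_i=\widetilde\xi_i\quad(i\neq j).
\]
In $\partial(M\times D^2)$ the group $\Lambda_n$ dies, so $r_i$ is homotopic to $\xi_i$. We obtain a surface $F(\cT)\subset X(\cT)$.

Consider the single relation $r_j=1$. It makes $R(\eta)$ commute with $\mu$. By Proposition~\ref{prop:word}, the relations of $Q_n$ hold, $\widetilde\xi_j=1$, and each entry of $\eta$ centralizes $P$. Completeness then shows that $\ker\Psi$ dies and that all of $K$ centralizes $P$. Hence, modulo $r_j$ alone,
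\begin{equation}\label{eq:strong}
\ker\Psi=1,\qquad R(\eta')=1\quad\text{for every list $\eta'$ of length $n$ in $K$.}
\end{equation}

Since the $\xi_i$ normally generate $\Pi$, the $g$ relations together are equivalent to $R(1,\ldots,1)=1$ and $K=1$. The first of these turns $\pi_1(Z)$ into
\[
\bigl((\Pi*B)\times\langle\mu\rangle\bigr)*_{B\times\langle\mu\rangle}Q_n ,
\]
and the second then gives \eqref{eq:group}. This proves (a).

We next show that the choices do not matter. By \eqref{eq:strong}, we may change $\widetilde\xi_i$ for any $i\neq j$. We may also multiply $r_i$ by $R(\eta')$ for any complete list $\eta'$. Now \eqref{eq:strong} holds modulo $r_i$, so we may delete $R(\eta)$ from $r_j$ and change $\widetilde\xi_j$. Since $g\geq2$, these steps connect any two sets of choices. Conjugating $\psi$ amounts to moving the basepoint around a loop of $M$, because $\psi$ is surjective. This is realized by a diffeomorphism relative to the boundary.

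For either move on $\xi_i$, choose $j\neq i$. In the case of (M1), \eqref{eq:strong} shows that the old and new $r_i$ are conjugate up to inversion modulo the other relations.

For (M2), let $\gamma$ be the surgery knot. Since $\psi(\gamma)=1$, we may take $r_i=\gamma$. Choose the other lifts and a complete list for $\pi_1(M\setminus\gamma)$. By Lemma~\ref{lem:complete}, these are valid choices for both $M$ and the surgered manifold. The other loops are thus the same on both sides, and they lie outside $\nu\gamma\times S^1$. Lemma~\ref{lem:twin} gives the required diffeomorphism.

All these diffeomorphisms are the identity near $\Sigma\times S^1$, which proves (b).
\end{proof}

\section{Colored links and band moves}\label{sec:links}

The remaining geometry is $3$-dimensional. We obtain triples by surgery on knots in a handlebody, and show that their equivalence classes are invariant under cobordism. In this section $C$ is a group containing $B$ that is normally generated by a fixed $3$-cycle $c\in B$.

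Let $Y\subset\R^3$ be the product of an interval with a planar disk with $g$ holes, and give it the induced spin structure. Choose a basis $y_1,\ldots,y_g$ of $\pi_1(Y)$ in which $y_2$ is parallel to the outer boundary and each other $y_i$ encircles one hole. The \emph{winding number} of a loop is its exponent sum in $y_2$.

A \emph{colored link} consists of an oriented framed link $L\subset\operatorname{int}Y$, a principal $C$-bundle over $Y\setminus L$, and a section over the framing push-off $L^+$ for which every meridian has holonomy $c$. Paths with endpoints on $L^+$ then have holonomy in $C$. The link is \emph{admissible} if
\begin{itemize}
\item its holonomy homomorphism is onto $C$;
\item its total winding number is one;
\item it represents zero in $\Omega_1^{\mathrm{Spin}}$.
\end{itemize}
For a knot, the last condition says that the framing is even. For an admissible link, loops with trivial holonomy represent every element of $\pi_1(Y)$, since any holonomy can be corrected by conjugates of meridians.

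For an admissible knot $\kappa$ with meridian $m$, the bundle and the spin structure extend over the surgered manifold $Y_\kappa$. Put
\[
\cT(\kappa)=\bigl(Y_\kappa,\psi,(y_1,m,y_3,\ldots,y_g)\bigr).
\]
Since $\pi_1(Y_\kappa)/\normal m=\pi_1(Y)/\normal\kappa$, this is a triple. By (M1), the representatives of the $y_i$ do not matter. Surgery on the dual knot, which represents $m$, returns $Y$ with the classes $y_1,\kappa,y_3,\ldots,y_g$. Modulo the others, $\kappa$ equals $y_2$. Surgery on a basis of loops in $\partial(Y\times D^2)$ gives the sphere, so
\begin{equation}\label{eq:sphere}
X(\cT(\kappa))\cong S^4 .
\end{equation}

A \emph{band} is an embedded rectangle attached to $L$ along two opposite sides, compatibly with the orientation, whose positive normal extends the push-off direction. It is \emph{neutral} if the push-off of its core has trivial holonomy. Surgery along a neutral band gives another colored link. Indeed, the loop running along the top of the band and back along its underside has holonomy $cc^{-1}=1$, and the section extends along the two new edges. This operation preserves admissibility, and its inverse is of the same kind.

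\begin{lemma}[Changing a band]\label{lem:band}
Let $L$ be an admissible link with two components. If $\kappa_b$ and $\kappa_{b'}$ are obtained by joining them along neutral bands $b$ and $b'$, then $\cT(\kappa_b)$ and $\cT(\kappa_{b'})$ are equivalent.
\end{lemma}

\begin{proof}
Write $b\sim b'$ for the conclusion. We first describe a basic slide. Let $\gamma$ be a knot disjoint from $L\cup b$, with trivial holonomy, that is freely homotopic in $Y$ to $y_i^{\pm1}$ for some $i\neq2$. Give it an even framing. Let $b\#\gamma$ be obtained by sliding the band over $\gamma$ along any arc. We claim that
\begin{equation}\label{eq:slide}
b\sim b\#\gamma .
\end{equation}

In both triples, represent the $i$-th class by $\gamma$ and apply (M2). In the manifold $Y^*$ obtained by surgery on $\gamma$, the two bands are isotopic in the complement of $L$. This identifies the two surgered manifolds, with their bundles, their spin structures and their classes $m$. Every other class is sent to a loop homotopic to it in $Y^*$, so it is preserved modulo $m$. Move (M1) now proves \eqref{eq:slide}.

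Moving the ends of a band along $L$ changes the knot by an isotopy and preserves neutrality. We may therefore assume that $b$ and $b'$ have the same ends. The winding numbers of the two components add up to one. By moving the ends around the components, we may also assume that the loop formed by the two cores has winding number zero.

The bands determine two paths in the frame bundle of $Y$ with the same endpoints. The spin structure assigns their difference a class $\epsilon(b,b')\in\Z/2$, which changes when one band is given a full twist. A slide preserves this class, because it is an isotopy in the spin manifold $Y^*$.

We can arrange that $\epsilon(b,b')=0$. To do so, rotate one end of $b$ three full turns around the strand of $L$ to which it is attached. This changes the framed knot only by an isotopy. The new band is neutral because $c^3=1$. The class $\epsilon$ changes because three is odd.

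The loops in $Y\setminus L$ with trivial holonomy and winding number zero form a group that maps onto $\normal{y_i:i\neq2}$. It is generated by the elements that map to conjugates of the $y_i^{\pm1}$, $i\neq2$. By \eqref{eq:slide}, we may thus assume that the two cores are homotopic in $Y\setminus L$ relative to their ends. The bands now differ by self-crossing changes and an even number of full twists.

Sliding over the same $\gamma$ with two even framings shows that an even number of twists preserves $\sim$. Suppose finally that $\bar b$ is obtained from $b$ by a self-crossing change. Let $\gamma'$ be the band sum of $\gamma$ with a small circle around $b$ at that crossing. This circle has trivial holonomy and is null-homotopic in $Y$, so $\gamma'$ is also allowed in \eqref{eq:slide}. For suitable sliding arcs, $b\#\gamma'$ and $\bar b\#\gamma$ agree up to an even number of twists. Hence $b\sim\bar b$.
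\end{proof}

A \emph{fusion} of an admissible link with $k$ components is a knot obtained by attaching $k-1$ disjoint neutral bands. Fusions exist because the holonomy is surjective. Two admissible links are \emph{cobordant} if they are related, through admissible links, by isotopies, neutral band surgeries, and the addition or deletion of split zero-framed unknots.

\begin{proposition}[Cobordism invariance]\label{prop:cobordism}
Fusions of cobordant admissible links determine equivalent triples.
\end{proposition}

\begin{proof}
First compare two fusions of one link. Their bands can be made disjoint, and each system forms a spanning tree on the set of components. We can pass between the trees by exchanging one edge at a time. At each exchange the common bands produce a link with two components, and Lemma~\ref{lem:band} applies.

If a band surgery joins two components, then a fusion of the new link is also a fusion of the old one. A surgery that splits a component is the inverse of such a surgery. Finally, a split unknot can be joined to the rest by a neutral band that misses its spanning disk. The result is isotopic to the link without that unknot.
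\end{proof}

\section{The action of the spin mapping class group}\label{sec:action}

Fix an even spin structure $q$, with stabilizer $\Gamma\leq\Mod(\Sigma)$. All even structures are equivalent, so we may identify $\Sigma$ with $\partial Y$ in such a way that $Y$ induces $q$. We find generators of $\Gamma$ that can be realized by the moves, and then prove Theorem~\ref{thm:family}.

\subsection{Generators}

Let $a\in H_1(\Sigma;\Z)$ be the meridian class for which $d\cdot a$ is the exponent sum of $y_1$ in $d$. Then $q(a)=0$. Let $\Gamma_0$ be generated by
\begin{equation}\label{eq:twists}
T_d\quad(q(d)=1),\qquad T_d^2\quad(q(d)=0),
\end{equation}
where $d$ ranges over the simple closed curves with $d\cdot a=\pm1$. When $g=2$, take $Y$ symmetric under the half-turn of the plane that exchanges the two holes. Let $\tau\in\Gamma$ be the boundary class of this half-turn.

\begin{lemma}[Generation]\label{lem:generation}
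Every nonseparating curve is a $\Gamma_0$-translate of a curve $d$ with $d\cdot a=\pm1$. Moreover, $\Gamma=\Gamma_0$ if $g\geq3$, and $\Gamma=\langle\Gamma_0,\tau\rangle$ if $g=2$.
\end{lemma}

\begin{proof}
Call an integral class $x$ even if $q(x)=0$, and let $\mathcal O$ be the union of the orbits of $\pm a$. Suppose that $x\in\mathcal O$, that $x'$ is even, and that $x\cdot x'=1$. Then $q(x+x')=1$, and a twist in the class $x+x'$ lies in $\Gamma_0$. It or its inverse sends $x$ to $-x'$. Thus $x'\in\mathcal O$.

Next let $x,u$ be even classes that form a basis of a rank-two direct summand. The solutions of $x\cdot v=u\cdot v=1$ form a coset of $\langle x,u\rangle^\perp$, and $q$ is not constant on this coset. If $x\cdot u$ is odd, this is because the complement is nondegenerate modulo two. If $x\cdot u$ is even, the complement contains $x$ modulo two, and adding $x$ changes $q(v)$. So there is an even solution, and $x\in\mathcal O$ if and only if $u\in\mathcal O$.

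Given any primitive even $x$, choose a rank-two summand containing $a$ and $x$. Choose an even $u$ that is primitive modulo this summand. Applying the preceding step twice gives $x\in\mathcal O$.

Every nonseparating curve $d$ has an even class $x$ with $d\cdot x=1$. If a first choice of $x$ is odd, add an odd class orthogonal to both $d$ and $x$. This proves the first assertion.

Hence $\Gamma_0$ contains the squares of all nonseparating twists, and all twists with $q(d)=1$. The squares generate the level-two subgroup \cite{Humphries}. In genus two this also follows from the braid relations among the five standard generators and the isomorphism $\mathrm{Sp}_4(\mathbb F_2)\cong S_6$. For $g\geq3$, transvections generate the orthogonal group of $q$ \cite{Dieudonne}, so $\Gamma_0=\Gamma$.

For $g=2$, the six odd vectors lie in two orthogonal planes. Transvections generate the index-two subgroup that preserves each plane. The odd vectors of the two handles lie in different planes, and $\tau$ exchanges them.
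\end{proof}

\subsection{The triple associated with a homomorphism}

Assume now that $C$ is also finitely generated and acyclic. Let $D=C\times\Z$, and form $\mathcal X$ by attaching a $2$-cell to the classifying space of $D$ along $(c,1)$. This element normally generates $D$, and $D$ has the homology of a circle. Thus $\mathcal X$ is simply connected and acyclic, hence contractible. We use it for a Pontryagin--Thom description of colored links; compare \cite{FRS}.

Write $Y=(\Sigma\times[0,1])\cup Y_0$, where $\Sigma\times0=\partial Y$ and $Y_0$ is a smaller handlebody. Given $\rho:\pi\to C$, choose a map
\[
h:\Sigma\times[0,1]\longrightarrow\mathcal X
\]
that classifies $\rho$ on $\Sigma\times0$, is constant near $\Sigma\times1$, and is transverse to the center $o$ of the $2$-cell. Then $L_h=h^{-1}(o)$ is a colored link, whose bundle is pulled back from $\mathcal X\setminus o$. The map $\mathcal X\setminus o\to S^1$ given by the factor $\Z$ produces a Seifert surface for $L_h$ in the collar that induces its framing. Extend the bundle trivially over $Y_0$.

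We add two links inside $Y_0$. The first, $A$, consists of three zero-framed parallel copies of the planar curve $y_2$. Give each of them holonomy $c$ with respect to their common orientation. Since $c^3=1$, the bundle is unchanged outside a solid torus. Now reverse the orientation of one copy. Since $c^{-1}$ is conjugate to $c$ in $B$, this gives a colored link, with winding number one. The second link, $O$, is a split zero-framed unlink whose meridians have holonomies that generate $C$. Then
\[
L(\rho)=L_h\sqcup A\sqcup O
\]
is admissible.

Its cobordism class depends only on the conjugacy class of $\rho$. Different choices of $O$ are related by adding and deleting unknots. Since $\mathcal X$ is contractible, any two choices of $h$ are joined by a homotopy that misses $o$ on $\Sigma\times0$ and is constant near $\Sigma\times1$. The preimage of $o$ under a generic such homotopy is a framed surface. Its critical points give births, deaths and band surgeries. The bands are neutral because the section extends over the push-off of this surface.

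Let $\cT(\rho)$ be the equivalence class of triples given by Proposition~\ref{prop:cobordism}. For any triple $\cT$, let $f^*\cT$ be obtained by precomposing its boundary identification with $f$.

\begin{proposition}[Equivariance]\label{prop:equivariance}
For every $f\in\Gamma$ and every $\rho:\pi\to C$, we have $f^*\cT(\rho)=\cT(\rho\circ f_*)$.
\end{proposition}

\begin{proof}
It suffices to treat the generators of Lemma~\ref{lem:generation}. Let $f$ be a twist in \eqref{eq:twists}, and place its curve $d$ on $\partial Y_0$. There it has trivial holonomy.

Choose a fusion $\kappa$ of $L(\rho)$ in $Y\setminus d$. It is homologous in $Y\setminus d$ to $y_2\subset Y_0$. Attaching two interlaced neutral bands to a short arc of $\kappa$ multiplies its class in $\pi_1(Y\setminus d)$ by a commutator of their core loops. These loops can be arbitrary, since their holonomy can be corrected by meridians. We may therefore replace $\kappa$ by a cobordant knot that is homotopic to $y_2$ in $Y\setminus d$.

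The quotient of $\pi_1(Y_\kappa)$ by $m,y_3,\ldots,y_g$ is now infinite cyclic, and $d$ generates it. By (M1), we may replace $y_1$ with $d$. Let $m_d$ and $l_d$ be the meridian and the surface longitude of $d$. If $q(d)=1$, the framings $l_d\pm m_d$ are even, and we apply (M2) once. If $q(d)=0$, we apply it twice, passing through the filling slopes
\[
m_d,\qquad l_d,\qquad m_d\pm2l_d .
\]
The spin structure extends over each of these fillings. With the appropriate sign, the result is to cut $Y$ along $\partial Y_0$ and reglue by $f$. Call the new handlebody $Y'$.

In $Y'$, the dual knot is isotopic to $d$, and $\kappa$ is still homotopic to $y_2$. Move (M1) restores $y_1$. The diffeomorphism $Y\to Y'$ that is the identity on $Y_0$ and $f\times\id$ on the collar preserves spin structures. It pulls $L(\rho)$ back to a choice of $L(\rho\circ f_*)$, and it pulls $\kappa$ back to a cobordant knot. This proves the claim for $f$.

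For $g=2$, the half-turn preserves $Y_0$ and $A$. It pulls $L(\rho)$ back to a choice of $L(\rho\circ\tau_*)$. Choose $\kappa$ homotopic to $y_2$ as above. The half-turn sends $y_1$ to $y_1^{-1}$ modulo $y_2$, so (M1) finishes the proof.
\end{proof}

\subsection{A uniform choice of $2$-knot}

The $2$-knot in Proposition~\ref{prop:lift} depends on the rank of the moves. To use one knot for all $\rho$, we carry out finitely many sequences of moves over a universal group.

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Put $C=V(G_0)$ and $\widetilde C=V(\pi*G_0)$, and let $\widetilde\rho:\pi\to\widetilde C$ be the restriction of $\iota$. Fix a $\widetilde C$-triple $\cT=\cT(\kappa)$ in the class $\cT(\widetilde\rho)$.

Choose finite symmetric generating sets of $\Gamma$ and $G_0$. For each generator $f$ of $\Gamma$, fix a representative $f_*\in\Aut(\pi)$, and let $\alpha_f\in\Aut(\widetilde C)$ be induced by $f_**\id$. For each generator $t$ of $G_0$, let $\alpha_t$ be induced by the automorphism of $\pi*G_0$ that conjugates $\pi$ by $t$ and fixes $G_0$.

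These automorphisms fix $B$. Applying one of them, say $\alpha$, to the coloring of $\cT$ therefore gives a triple in $\cT(\alpha\circ\widetilde\rho)$. By Proposition~\ref{prop:equivariance} and conjugacy invariance, there are equivalences
\[
\alpha_f\cT\sim f^*\cT,\qquad \alpha_t\cT\sim\cT .
\]
Let $d$ bound the ranks of these finitely many sequences of moves.

For $\rho:\pi\to G_0$, let $p_\rho:\widetilde C\to C$ be the surjection induced by $(\rho,\id):\pi*G_0\to G_0$. Then
\[
p_\rho\alpha_f=p_{\rho f_*},\qquad p_\rho\alpha_t=p_{t\rho t^{-1}} .
\]
Composing all colorings with $p_\rho$ gives equivalences of $C$-triples
\[
p_{\rho f_*}\cT\sim f^*(p_\rho\cT),\qquad p_{t\rho t^{-1}}\cT\sim p_\rho\cT .
\]
Their rank is at most $d$ for every $\rho$.

Define $F_\rho=F(p_\rho\cT)$ using Proposition~\ref{prop:lift}. By \eqref{eq:sphere}, this surface lies in $S^4$. Its group is \eqref{eq:group}, which contains $G_0$ through $\iota$, and its push-off is $\rho$. The last two equivalences give the required diffeomorphisms for the generators. Composing them gives the general case.
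\end{proof}

\section{Construction of the surfaces and proofs of the main results}\label{sec:proofs}

It remains to choose $\rho$ and to exclude the classes outside $H$. We arrange that the conjugacy class of one element of the exterior group has stabilizer exactly $H$. A satellite operation then makes that class recognizable.

\begin{lemma}[A curve without symmetries]\label{lem:curve}
There is an element $1\neq w\in\pi$ such that $f_*(w)$ is conjugate to a power of $w$ only when $f=1$.
\end{lemma}

\begin{proof}
Choose distinct primitive unoriented closed curves $d_1,\ldots,d_k$ that fill $\Sigma$ and are not all fixed by any nontrivial mapping class. For $g\geq3$, simple curves suffice; see \cite{FM} or the filling systems of \cite{Niu}. For $g=2$, simple curves leave only the hyperelliptic involution. It inverts generators $u,v$ of a one-holed torus, so it moves the additional curve $u^2vuv^2$.

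We use Bonahon's geodesic currents \cite{Bonahon}. Weighted closed curves are dense among currents, the intersection number is continuous, and the currents of unit length form a compact set. Put $\nu=\sum_j j\,d_j$, and choose primitive closed curves $w_n$ and weights $t_n$ with $t_nw_n\to\nu$. Since $\nu$ fills, there is $\varepsilon>0$ such that, for all large $n$ and all currents $\nu'$,
\[
i(\nu',t_nw_n)\geq\varepsilon\operatorname{length}(\nu').
\]

Suppose that each $w_n$ is fixed by some $f_n\neq1$. Then $i(f_n\nu,t_nw_n)=i(\nu,t_nw_n)$ is bounded, so the curves $f_n(d_j)$ have bounded length. Only finitely many $f_n$ occur. One of them fixes infinitely many $w_n$, and hence fixes $\nu$. It then fixes every $d_j$, a contradiction. Thus some $w_n$ has trivial stabilizer. Since it is primitive, it has the required property.
\end{proof}

\begin{lemma}[Encoding the subgroup]\label{lem:encoding}
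Let $H\leq\Mod(\Sigma)$ be recursively enumerable. There are a finitely presented group $G_0$ and an injection $\rho:\pi\to G_0$ with the following properties. If $f\in H$, then $\rho\circ f_*$ is conjugate to $\rho$. If $f\notin H$, then $\rho(f_*(w))$ is not conjugate to a power of $\rho(w)$.
\end{lemma}

\begin{proof}
The group $A=\Aut^+(\pi)$ is finitely presented, and the preimage $\widetilde H\leq A$ of $H$ is recursively enumerable. Hence $A*_{\widetilde H}A$ is finitely generated and recursively presented. By Higman's theorem \cite{Higman}, it embeds in a finitely presented group $N$. Thus $N$ contains two copies $A_1,A_2$ of $A$ that intersect in $\widetilde H$.

Take two copies $\pi^{(1)},\pi^{(2)}$ of $\pi$, and put
\[
G_0=\Bigl((\pi^{(1)}\rtimes A_1)*_{A_1}N*_{A_2}(\pi^{(2)}\rtimes A_2)\Bigr)\Big/\normal{[\pi^{(1)},\pi^{(2)}]},
\qquad \rho(x)=x^{(1)}x^{(2)} .
\]
This group is finitely presented. Conjugation by $h\in\widetilde H$ carries $\rho$ to $\rho\circ h$.

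There is a natural homomorphism from $G_0$ to the twisted wreath product
\[
\Bigl(\bigoplus_{N/A_1}\pi\times\bigoplus_{N/A_2}\pi\Bigr)\rtimes N ,
\]
in which $A_i$ acts on the coordinate at the base coset by its action on $\pi$. For $x\neq1$, the image of $\rho(x)$ is supported exactly at the two base cosets. In particular, $\rho$ is injective.

An element conjugating $\rho(x)$ to $\rho(x')$ must fix both base cosets, so its image in $N$ lies in $A_1\cap A_2=\widetilde H$. Since $\widetilde H$ contains the inner automorphisms, $x'=h(x)$ for some $h\in\widetilde H$. Lemma~\ref{lem:curve} now gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (iii) implies (i) and (ii). Each of these implies (iv) by Proposition~\ref{prop:necessary}.

Assume (iv), and let $q$ be an even spin structure preserved by $H$. Take $G_0$ and $\rho$ from Lemma~\ref{lem:encoding}, and the surface $F_\rho$ from Theorem~\ref{thm:family}. Let $\omega$ be a loop in its exterior that represents $\rho(w)$. Perform a satellite operation along $\omega$ with the spun trefoil, whose group is $J$. The resulting surface $F\subset S^4$ has exterior group
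\begin{equation}\label{eq:final}
G'=Q_n*_{B\times\langle\mu\rangle}(C\times\langle\mu\rangle)*_{\langle\rho(w)\rangle}J,
\qquad C=V(G_0),
\end{equation}
and its push-off is still $\rho$.

Let $f\in H$. Theorem~\ref{thm:family} gives a self-diffeomorphism of $(S^4,F_\rho)$ that induces $f$. It carries $\omega$ to a loop representing $\rho(f_*(w))$, which is conjugate to $\rho(w)$. After an isotopy in the exterior, it fixes $\omega$ pointwise. It preserves the spin structure of $S^4$, and hence the framing of $\omega$. We may therefore make it the identity near $\omega$. It then extends over the inserted $2$-knot exterior. Thus $H\leq E^+(F)$.

Conversely, let $f\in E^+_{\TOP}(F)$. Lemma~\ref{lem:exterior} gives an automorphism of $G'$ that fixes $\mu$ and sends $\rho(w)$ to $\rho(f_*(w))$. The longitude $\lambda\in J$ commutes with $\rho(w)$. By the normal form in \eqref{eq:final}, it does not commute with $\mu$. Hence the centralizer of $\rho(f_*(w))$ is not contained in $C\times\langle\mu\rangle$.

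In the Bass--Serre tree of \eqref{eq:final}, the element $\rho(f_*(w))$ fixes the vertex with stabilizer $C\times\langle\mu\rangle$. If this were its only fixed vertex, its centralizer would lie in that stabilizer. So it fixes an adjacent edge. It is therefore conjugate within $C\times\langle\mu\rangle$ into $B\times\langle\mu\rangle$ or into $\langle\rho(w)\rangle$. The first case is impossible for an element of $C$ of infinite order. Thus $\rho(f_*(w))$ is conjugate in $C$, and hence in $G_0$, to a power of $\rho(w)$. Lemma~\ref{lem:encoding} gives $f\in H$. We have proved that
\[
E^+(F)=E^+_{\TOP}(F)=H .
\]

Finally, take the connected sum of $F$ with $k$ spun trefoils. Each extension of a class in $H$ can be made the identity on a ball that meets $F$ in a disk, so $H$ still extends. The sum only enlarges the vertex group $Q_n$ in \eqref{eq:final}, so the upper bound is unchanged. It multiplies the number of homomorphisms to $S_3$ that send $\mu$ to $(1\,2)$ by $3^k$. This number is finite and positive, so the surfaces are pairwise topologically inequivalent.
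\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ambient}]
Necessity is Proposition~\ref{prop:necessary}. Taking the connected sum with $X$ away from a surface changes neither its exterior group nor its push-off. It also preserves extendability, since a diffeomorphism can be made the identity on a ball in the exterior. The preceding proof therefore covers the case in which $X$ is spin.

Suppose that $X$ is not spin. Then it contains an immersed sphere on which $w_2$ is nonzero. In any connected sum with $X$, sweeping a short arc of a loop over this sphere gives an isotopy that exchanges the two framings of the loop. After summing with $X$, the surgeries in Section~\ref{sec:triples} therefore do not depend on framings or on the spin structure of $M$. In particular, the proof of Lemma~\ref{lem:twin} gives invariance under (M2) for every integral framing.

Fix any even $q$. With this larger set of moves, the proof of Proposition~\ref{prop:equivariance} applies to $T_d$ for every $d$ with $d\cdot a=\pm1$. By Lemma~\ref{lem:generation}, these twists generate a group that contains all nonseparating twists, so they generate $\Mod(\Sigma)$. The proof of Theorem~\ref{thm:family} now gives surfaces $F_\rho\subset X$ for which the conclusion holds for every $f\in\Mod(\Sigma)$.

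For any recursively enumerable $H$, repeat the proof of Theorem~\ref{thm:main} with these surfaces. The only other use of the spin structure was to preserve the framing of $\omega$. Here that framing can be corrected by the isotopy described above.
\end{proof}

\end{document}
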